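# The Matrix–Vector Complexity of Low-Rank Approximation, Up to Universal Constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constant factors, the number of adaptive matrix–vector products needed for $(1+\varepsilon)$ rank-$k$ approximation in the Schatten-$p$ norm. The result covers every dimension, every rank, every $1\le p\le\infty$, and every $\varepsilon$ below a universal constant. Previously the complexity was known only up to polylogarithmic factors, and we improve both the upper and the lower bounds. In dimension $N$, the answer is $\Theta(\min\{N,k\varepsilon^{-1/3}\log^{2/3}(1/\varepsilon)\})$ for the Frobenius norm and $\Theta(\min\{N,k\varepsilon^{-1/2}\log(eN/k)\})$ for the spectral norm.

## 1. Introduction

Let $A\in\mathbb R^{n_1\times n_2}$, $N=\min\{n_1,n_2\}$ and $1\le k<N$. A randomized algorithm adaptively requests exact products $Av$ or $A^\top u$. Other computation is free. On every input, with probability at least $2/3$, it must output a rank-$k$ orthogonal projector $P$ with
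$$\|A(I-P)\|_{S_p}\le(1+\varepsilon)\,\mathrm{OPT},\qquad \mathrm{OPT}=\min_{P_*}\|A(I-P_*)\|_{S_p},$$
where the minimum is over rank-$k$ orthogonal projectors. Let $Q_p^*$ be the least worst-case number of products. This is the model of Zhang et al. [1].

### Previous results

* Musco and Musco [2] proved $O(k\varepsilon^{-1/2}\log N)$ for $p\in\{2,\infty\}$.
* Bakshi, Clarkson and Woodruff [3] proved $O\big(k\log(N/\varepsilon)(p^{1/6}\varepsilon^{-1/3}+\sqrt p)\big)$. They also proved $\Omega(\varepsilon^{-1/3})$ for $k=1$ and fixed $p$.
* For $k=1$, Bakshi and Narayanan [4] proved $O(p\,\varepsilon^{-1/3}\log(1/\varepsilon))$, and a spectral lower bound $\Omega(\varepsilon^{-1/2}\log N)$ when $N\ge\mathrm{poly}(1/\varepsilon)$. They posed two open questions: the exact spectral complexity for general $k$, and the joint dependence on $p$, $\log N$ and $\varepsilon$.
* For the related problem of PCA, Simchowitz, El Alaoui and Recht [5] proved $\Omega(k\log N/\sqrt{\mathrm{gap}})$ when $N\ge\mathrm{poly}(k,1/\mathrm{gap})$.
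* Zhang et al. [1] proved $\Omega(\min\{N,\ kp^{1/6}\varepsilon^{-1/3},\ k\varepsilon^{-1/2}\})$ for $p\ge2$, and the analogue for each fixed $p<2$. They left the logarithmic factors open.

### The new result

Put
$$\Lambda=\log\frac{eN}{k},\qquad L=\log\Big(e+\frac1{p\varepsilon}\Big).$$

**Theorem 1.** *There is a universal $\varepsilon_0>0$ such that, for all $1\le k<N$, $1\le p\le\infty$ and $0<\varepsilon\le\varepsilon_0$,*
$$Q_p^*=\Theta\left(\min\left\{N,\quad \frac{k\Lambda}{\sqrt\varepsilon},\quad \frac{k\,p^{1/6}L^{2/3}}{\varepsilon^{1/3}}+k\sqrt{p\min\{p,\Lambda\}}\right\}\right),$$
*with universal implied constants. For $p=\infty$ the third entry is omitted.*

This removes all hidden logarithms from the main theorem of [1] and answers both questions of [4]. It has three notable special cases.

1. For fixed $p<\infty$, $Q_p^*=\Theta_p(\min\{N,k\varepsilon^{-1/3}\log^{2/3}(1/\varepsilon)\})$. Neither the best previous upper bound nor the best previous lower bound was tight, even for $k=1$ and $p=2$.
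2. $Q_\infty^*=\Theta(\min\{N,k\varepsilon^{-1/2}\log(eN/k)\})$, with no assumption that $N$ is large.
3. $\sup_NQ_p^*=\Theta(kp+kp^{1/6}\varepsilon^{-1/3}L^{2/3})$. Every dimension-free bound must therefore grow linearly in $p$.

### Methods and credit

The lower bound builds on Wishart conditioning [6], its rectangular version with a $k$-dimensional kernel [1], and a determinant potential in the spirit of [5]. We tilt the Wishart law by two determinants. One opens a spectral gap. The other packs many eigenvalues next to the gap, while the dimension stays proportional to the number of queries. We control the resulting posterior by integration by parts, as in the loop equations of random matrix theory.

The upper bound is attained by the block Krylov method [2] with block size $10k$, or by reading the whole matrix. We use the pinching inequality and the trade-off between tail mass and spectral gaps from [3, 4]. The main new ingredient is a block deflation lemma, Lemma 9.

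Throughout, $c,C>0$ are universal constants that may change from line to line. Apart from $A,N,k,p,\varepsilon,\Lambda,L$, notation is local to each section.

## 2. Standard facts

Let $T_n$ be the Chebyshev polynomial.

**(F1) Fejér filter.** For $n\ge2$, let $\omega_n(y)=\frac{1-T_n(1-2y)}{2n^2y}$. This is a polynomial of degree $n-1$ with $\omega_n(\sin^2\theta)=\big(\frac{\sin n\theta}{n\sin\theta}\big)^2$ and $\omega_n(0)=1$. On $(0,1]$,
$$0\le\omega_n(y)\le\min\{1/(n^2y),\ 1-c\min(1,n^2y)\}.$$
All its roots are positive, so $\omega_n(-y)\ge1+(n^2-1)y/3$ for $y\ge0$.

**(F2) Chebyshev filter.** For $\gamma\in(0,1)$ and $\xi\in(0,1]$, a rescaled $T_n$ with $n=O(\gamma^{-1/2}\log(e/\xi))$ has modulus at most $\xi$ on $[0,1-\gamma]$, equals $1$ at $1$, and is at least $1$ on $[1,\infty)$.

**(F3) Wishart matrices.** Let $\mathcal W_n(n+\nu)$ be the law of the Gram matrix of an $(n+\nu)\times n$ standard Gaussian matrix, where $\nu\ge8$. Order its eigenvalues increasingly. By [7, Prop. 10.4],
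$$\Pr\big[\lambda_1^{-1/2}\ge et\sqrt{n+\nu}/(\nu+1)\big]\le t^{-\nu}\qquad(t\ge1).$$
Deleting $i-1$ columns and using interlacing gives
$$\|1/\lambda_i\|_{L^j}\le C(n+\nu)/(\nu+i)^2\qquad(1\le j\le\nu/4).$$

**(F4) Gaussian norms** [7, §10]. If $B$ is fixed and $\Omega$ is standard Gaussian with $b$ columns, then
$$\Pr\big[\|B\Omega\|>\|B\|_F+\|B\|(\sqrt b+t)\big]\le e^{-t^2/2}.$$
In particular, there is a universal $C_0$ such that $\mathcal W_n(n')$ with $n\le n'\le2d$ has norm at most $C_0d$, except with probability $e^{-d}$.

## 3. The cost of finding a hidden kernel

**Theorem 2.** *There is a universal $\ell_0$ with the following property. Let $k\ge1$, $\ell\ge\ell_0$, $\kappa\ge1$ and $\gamma=\ell^{-2}$. There is a random positive semidefinite matrix $W$ of order $d\le Ck(e^\kappa+\kappa\ell)$, with a $k$-dimensional kernel and positive eigenvalues $\lambda_j$, such that:*

*(a) The event $\mathcal G$ that every $\lambda_j$ lies in $[\gamma,1]$ has probability at least $0.9$.*

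*(b) $\mathbb E\sum_je^{-y\lambda_j}\le Ck(e^\kappa+\kappa\ell/\sqrt y)$ for every $y>0$.*

*(c) For any algorithm making at most $ck\kappa\ell$ queries to $W$, the following event has probability at most $0.1$: $\mathcal G$ holds, and the span of the queries contains a subspace $\mathcal Z$ of dimension at least $k/2$ on which $z^\top Wz\le\frac\gamma2\|z\|^2$.*

Let $U$ be an orthonormal basis of $\ker W$. On the event in (c),
$$\|U^\top z\|^2\ge\|z\|^2/2\qquad(z\in\mathcal Z).\tag{1}$$
By fixing the seed and orthogonalizing, we may assume that the algorithm is deterministic and makes exactly $q$ orthonormal queries $v_1,\dots,v_q$.

### 3.1 The ensemble and its posterior

Let $R\ge R_0$ be an integer, where $R_0$ is a large constant. Set
$$s=kR,\qquad a=s+k-1,\qquad\delta=2/R.$$
Let $r\ge0$ be an integer and $\beta>0$. Assume $k+s+r\le d/4$ and $q\le d/4$. Take $W=XX^\top$, where $X\in\mathbb R^{d\times(d-k)}$ has density proportional to
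$$\det(X^\top X)^{s/2}\,\det(I+X^\top X)^{-r/2}\,e^{-\beta\|X\|_F^2/2}.$$

Let $\mathcal F_t$ be the transcript after $t$ queries, and write $\mathbb E_t$ and $\Pr_t$ for conditioning on it. Put
$$V_t=\mathrm{span}(v_1,\dots,v_t),\qquad\mathcal T_t=(WV_t)^\perp,\qquad D=d-t.$$
The spaces $\mathcal T_t$ are known to the algorithm, decrease with $t$, and contain $\ker W$. Almost surely $W$ is positive definite on $V_t$, so $\mathbb R^d=V_t\oplus\mathcal T_t$. Define four quadratic forms on $\mathcal T_t$:
$$E(u)=\|u\|^2,\qquad J(u)=\min_{x\in V_t}\|u-x\|^2,$$
$$M(u)=\min_{x\in V_t}\big(\|u-x\|^2+x^\top Wx\big),\qquad S(u)=u^\top Wu.$$
The first three are $\mathcal F_t$-measurable and satisfy $0\prec J\preceq M\preceq E$. The transcript and $S$ together determine $W$. We use the same letter for a form and its matrix in a given basis, and add a subscript $t$ when needed.

**Lemma 3.** *In any $\mathcal F_t$-measurable basis of $\mathcal T_t$, the conditional law of $S$ is that of $XX^\top$, where $X\in\mathbb R^{D\times(D-k)}$ has density proportional to*
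$$\det(X^\top E^{-1}X)^{s/2}\det(S+M)^{-r/2}e^{-\beta\operatorname{tr}(J^{-1}S)/2}.\tag{2}$$

*Proof.* In a $J$-orthonormal basis, $S$ is the Schur complement of $W$ with respect to $V_t$. Suppose first that $s=r=0$. Then (2) is the deferred-decision lemma of [6, 1], and follows by induction. Rotate the columns of the current Gaussian factor so that the queried row is a positive multiple of the first coordinate vector. The reply reveals exactly the first column. The remaining block is a fresh Gaussian factor for the next Schur complement.

In general, Bayes' rule multiplies this law by the two determinants. For $z>0$, the Schur formula shows that $\det(W+zI)$ is an $\mathcal F_t$-measurable multiple of $\det(S+M^{(z)})$, where
$$M^{(z)}(u)=\min_{x\in V_t}\big(z\|u-x\|^2+x^\top Wx\big).$$
Taking $z=1$ gives the second factor in (2). As $z\to0$, we have $M^{(z)}/z\to E$, so
$$z^{-k}\det(XX^\top+M^{(z)})\to\det E\cdot\det(X^\top E^{-1}X).$$
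This gives the first factor. Finally, (2) keeps its form under a change of basis. ∎

Write $S=O\,\mathrm{diag}(0_k,\sigma)\,O^\top$, where $O=[K,o_1,\dots,o_{D-k}]$ is orthogonal and $K$ has $k$ columns. Put
$$F=K^\top EK,\qquad\Pi=I-KK^\top,\qquad\tau=\operatorname{tr}S^+,\qquad T=\beta J^{-1}+r(S+M)^{-1}.$$
Jacobi's complementary minor identity gives $\det(X^\top E^{-1}X)=\det F\prod_j\sigma_j/\det E$. With the Jacobian of the singular value decomposition, the density of $(O,\sigma)$ with respect to Haar and Lebesgue measure is therefore proportional to
$$(\det F)^{s/2}\det(S+M)^{-r/2}e^{-\beta\operatorname{tr}(J^{-1}S)/2}\prod_j\sigma_j^{a/2}\prod_{i<j}|\sigma_i-\sigma_j|.\tag{3}$$

Given $K$, the restriction of $S$ to $K^\perp$ has a Lebesgue density on the positive definite cone. This density vanishes on the boundary, and its logarithmic gradient is $\frac12(aS^+-\Pi T\Pi)$. Integrate by parts against the constant $1$, and against $1/\tau$ in the direction $\Pi$. The derivative of $1/\tau$ in that direction is $\operatorname{tr}((S^+)^2)/\tau^2\le1$, so
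$$a\,\mathbb E_tS^+=\mathbb E_t[\Pi T\Pi],\qquad\mathbb E_t\big[\operatorname{tr}(\Pi T)/\tau\big]\le a+2.\tag{4}$$

### 3.2 A potential and a rotation inequality

Let $0\prec G\preceq E$ be an $\mathcal F_t$-measurable form on $\mathcal T_t$, and work in a $G$-orthonormal basis. Then $E\succeq I$ and $F\succeq I$. Write $\tau(G)$ for the value of $\tau$ in this basis. Equivalently,
$$\tau(G)=\sum_j\min_{x\in\ker W}G(u_j+x),\tag{5}$$
where $(u_j)$ is any $S$-orthonormal basis of $\mathcal T_t/\ker W$. Let $G_U$ be the Gram matrix of the columns of $U$ under $G$. Our potential is
$$\Psi(G)=\log\det\big(I+(I-G_U)/\delta\big).$$
Restricting $G$ to $\mathcal T_{t+1}$ leaves $\Psi$ unchanged and, by (5), does not increase $\tau$.

A *move* replaces $G=I$ by $I-\theta ee^\top$, where the unit vector $e$ and $\theta\in[0,1]$ are $\mathcal F_t$-measurable. Before the move, define
$$\Gamma=((1+\delta)F-I)^{-1},\qquad\mathcal E=e^\top K(I+\Gamma)K^\top e,\qquad\mathcal D=e^\top S^+e.$$
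In these coordinates we may take $U=KF^{-1/2}$. The matrix determinant lemma shows that the move increases $\Psi$ by $\log(1+\theta e^\top K\Gamma K^\top e)$. Taking $u_j=o_j/\sqrt{\sigma_j}$ in (5) as well, we obtain:
$$\Psi\text{ increases by at most }\theta\mathcal E;\qquad\text{if }\theta<1,\ \tau\text{ decreases by at least }\theta\mathcal D.\tag{6}$$

**Lemma 4.** *Let $\tau_*>0$ and $\Xi=1+s\|W^+\|/\tau_*$. Suppose that either $\Pi TK=0$ almost surely or $T\preceq\delta\tau_*I$ almost surely. Then*
$$\mathbb E_t[\mathcal E\,\mathbf 1_{\tau\ge\tau_*}]\le\frac{10s}{\tau_*}\,\mathbb E_t[\Xi\,\mathcal D].$$

*Proof.* Condition also on $\sigma$. Let $\partial_{ij}$ be the infinitesimal rotation of the columns of $O$ with $\partial_{ij}K_i=o_j$ and $\partial_{ij}o_j=-K_i$. It preserves Haar measure. Applied to the logarithm of (3), it gives
$$s\,(F^{-1}K^\top Eo_j)_i+\sigma_j\,o_j^\top TK_i.$$
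Set
$$w=S^+e,\qquad\zeta=(I+\Gamma)K^\top e,\qquad\xi=F^{-1}K^\top Ew,\qquad f_{ij}=\sigma_j^{-1}(e^\top o_j)\zeta_i.$$
Using $\partial\Gamma=-(1+\delta)\Gamma(\partial F)\Gamma$ and $(1+\delta)F\Gamma=I+\Gamma$, we compute
$$\sum_{i,j}\partial_{ij}f_{ij}=-\tau\mathcal E+(k+\operatorname{tr}\Gamma)\mathcal D-\xi^\top\big((\operatorname{tr}\Gamma)I+\Gamma\big)\zeta.$$
The three terms come from differentiating $e^\top o_j$, $K^\top e$ and $\Gamma$, respectively. With $z=((s-\operatorname{tr}\Gamma)I-\Gamma)\zeta$, integration by parts gives
$$\tau\,\mathbb E_t[\mathcal E\mid\sigma]=\mathbb E_t\big[(k+\operatorname{tr}\Gamma)\mathcal D+\xi^\top z+e^\top\Pi TK\zeta\ \big|\ \sigma\big].\tag{7}$$
Since $\Gamma\preceq I/\delta$, we have $k+\operatorname{tr}\Gamma\le s$ and $0\preceq(s-\operatorname{tr}\Gamma)I-\Gamma\preceq sI$.

For the second term, let $w_0=w-K\xi$. This vector is $E$-orthogonal to the kernel, so
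$$w_0^\top Ew_0\le\|W^+\|\,w_0^\top Sw_0=\|W^+\|\mathcal D.$$
Since $K^\top w=0$, we have $\xi^\top z=-w_0^\top(K-EKF^{-1})z$. Moreover,
$$(K-EKF^{-1})^\top E^{-1}(K-EKF^{-1})=K^\top E^{-1}K-F^{-1}\preceq I-F^{-1},$$
and $(I-F^{-1})(I+\Gamma)\preceq I$. Cauchy–Schwarz now gives $|\xi^\top z|\le s\sqrt{\|W^+\|\mathcal D\mathcal E}$.

The third term in (7) vanishes under the first hypothesis. Under the second, it is at most $\sqrt{2\tau_*\mathcal E\,e^\top\Pi T\Pi e}$, because $\|\zeta\|^2\le2\mathcal E/\delta$.

Multiply (7) by $\mathbf 1_{\tau\ge\tau_*}$, average over $\sigma$, and use (4). With $x=\mathbb E_t[\mathcal E\mathbf 1_{\tau\ge\tau_*}]$,
$$\tau_*x\le s\,\mathbb E_t\mathcal D+\sqrt x\,\Big(s\sqrt{\mathbb E_t[\|W^+\|\mathcal D]}+\sqrt{2\tau_*a\,\mathbb E_t\mathcal D}\Big).$$
The claim follows from the arithmetic–geometric mean inequality and $a\le2s$. ∎

### 3.3 Proof of Theorem 2 when $\kappa\ge2\log\ell$

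Take $r=0$, $R=\lceil R_0e^{\kappa/2}\rceil$, $d=\lceil c_1s\ell\rceil$ and $\beta=C_0d$. Here $c_1$ is a small constant, and $\ell_0$ is chosen large afterwards. Then $\beta X^\top X\sim\mathcal W_{d-k}(d+s)$, so (a) follows from (F3) and (F4). Since $d\le Cke^\kappa$, part (b) is immediate.

For (c), use $G=J_t$. Then $T=\beta I$, so $\Pi TK=0$. Each query is a move with $\theta=1$ followed by restriction, because $J_{t+1}(u)=J_t(u)-(v_{t+1}^\top u)^2$.

Put $\tau_*=\beta d/(600s)$. By (5), $\tau(J_t)$ is nonincreasing in $t$. By (4) and Markov's inequality, $\tau(J_q)\ge\tau_*$ with probability at least $0.99$.

By (F3), $\|\Xi\|_{L^2}\le C$. Given $\mathcal F_t$ and $K$, the restriction of $\beta S$ to $K^\perp$ has law $\mathcal W_{D-k}(D+s)$. Hence $\mathcal D$ is distributed as $\beta\|\Pi e\|^2/\chi^2_{s+k+1}$, and $\|\mathcal D\|_{L^2}\le C\beta/s$. Lemma 4 and (6) give
$$\mathbb E\big[\Psi(J_q)\mathbf 1_{\tau(J_q)\ge\tau_*}\big]\le Cqs/d\le Cq/(c_1\ell).$$

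On the event in (c), (1) shows that $I-(J_q)_U=U^\top\Pi_{V_q}U$ has at least $k/2$ eigenvalues of size at least $1/2$. Thus $\Psi(J_q)\ge\frac k4\log R\ge k\kappa/8$. Markov's inequality proves (c). ∎

### 3.4 Proof of Theorem 2 when $\kappa<2\log\ell$

In this range $d$ must be comparable to the number of queries. Even random queries then have constant overlap with the kernel, so $G=J_t$ is no longer useful. We use a form close to $M_t$ instead.

Take
$$R=\lceil R_0e^{\kappa/10}\rceil,\qquad m=kR^3,\qquad r=m+a,\qquad h=\eta kR^2\log R,$$
$$d=\lceil c_1\eta k\ell\log R\rceil,\qquad\beta=h^2/d,\qquad q=\lfloor d/4\rfloor.$$
We choose $c_1$ and $\eta$ small, then $R_0$ large, then $\ell_0$ large. The constants in Lemmas 5–7 and in (11) do not depend on these choices. Since $R^4\le CR_0^4\ell^{4/5}$, we may assume $d\ge kR^4$ and $1\le h\le m/2$.

The matrix in Theorem 2 will be $\beta W/(C_0d)$. We work with the unscaled $W$. Put $\tau_0=\operatorname{tr}W^+$ and $\tau_*=c_2m^2/s$, where the universal constant $c_2$ is fixed in Lemma 6.

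**Lemma 5 (spectrum).** *Parts (a) and (b) hold for $\beta W/(C_0d)$. Moreover, $\mathbb E[\Xi\tau_0\mathbf 1_{\Xi>C}]\le1$ for a universal $C$.*

*Proof.* Let $\widehat W=X^\top X$. Given $\widehat W$, draw $Z$ with $r$ independent $N(0,(I+\widehat W)^{-1})$ columns. The joint density is proportional to
$$(\det\widehat W)^{a/2}\exp\Big(-\tfrac12\operatorname{tr}\big(\widehat W(\beta I+ZZ^\top)\big)-\tfrac12\|Z\|_F^2\Big).$$
Hence $\widehat W^{-1}$ has the same spectrum as $W_0^{-1/2}(\beta I+ZZ^\top)W_0^{-1/2}$, where $W_0\sim\mathcal W_{d-k}(d+s)$ is independent of $Z$. With eigenvalues in increasing order, it follows that
$$\|W\|\le\frac{\|W_0\|}\beta,\qquad\lambda_{i+r}(\widehat W)\ge\frac{\lambda_i(W_0)}\beta,\qquad\|W^+\|\le\beta\|W_0^{-1}\|+\|Z^\top W_0^{-1}Z\|.$$

Let $1\le j\le s/4$ and $B_0=\operatorname{tr}(I+\widehat W)^{-1}$. By (F3),
$$\|B_0\|_{L^j}\le r+\sum_i\min\{1,Ch^2/i^2\}\le Cm.$$
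By (F4), $\|Z\|^2$ then has $L^j$ norm at most $Cm$. Given $Z$, the compression of $W_0^{-1}$ to the range of $Z$ is the inverse of a $\mathcal W_r(r+s+k)$ matrix. So (F3) shows that $\|W^+\|$ has $L^j$ norm at most $C(h^2+m^2)/s^2\le CR^4$.

Thus, with probability at least $0.9$, the rescaled positive eigenvalues lie between $cR^{-4}h^2/d^2$ and $1$. The former is at least $\gamma$ when $c_1$ is small, which proves (a). For (b), the expectation is at most
$$r+\sum_i\min\{1,Cd^2/(yi^2)\}\le r+Cd/\sqrt y.$$

Finally, $\|\Xi\|_{L^{s/4}}\le C$, so $\Pr[\Xi>eC]\le e^{-s/4}$. Also $\tau_0\le(1+\|W^+\|)B_0$. Hölder's inequality bounds the required expectation by $CmR^4e^{-s/8}\le1$. ∎

The next lemma shows that $\tau$ can lose only a small part of its initial value. The leading terms in (i) and (ii) agree exactly.

**Lemma 6 (budget).** *Let $G$ be $\mathcal F_t$-measurable, with $0\prec G\preceq M$ and $\operatorname{rank}(M-G)\le n$. Then:*

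*(i) $a\,\mathbb E\tau_0\le m^2/4+3mh$.*

*(ii) $a\,\mathbb E_t\tau(G)\ge m^2/4-m/2-rn$.*

*(iii) If $n\le m/10^4$, then $\Pr_t[\tau(G)<\tau_*]\le0.01$.*

*Proof.* Use (3) in an $M$-orthonormal basis and condition on $O$. On the chamber $0<\sigma_1<\sigma_2<\cdots$, the density is proportional to
$$\prod_i\sigma_i^{a/2}(1+\sigma_i)^{-r/2}e^{-\beta_i\sigma_i/2}\prod_{i<l}(\sigma_l-\sigma_i),\qquad\beta_i=\beta\,o_i^\top J^{-1}o_i>0.$$
It vanishes on the boundary. For each vector field $(f_i)$ used below, integration by parts gives
$$\mathbb E\Big[2\sum_i\partial_if_i+\sum_{i\ne l}\frac{f_i-f_l}{\sigma_i-\sigma_l}+\sum_if_i\Big(\frac a{\sigma_i}-\frac r{1+\sigma_i}-\beta_i\Big)\Big]=0.\tag{8}$$
Put $B=\sum_i(1+\sigma_i)^{-1}=\operatorname{tr}(M(S+M)^{-1})-k$. The last expression is independent of the basis.

(i) At $t=0$, every $\beta_i$ equals $\beta$. The choice $f_i=1$ gives $r\,\mathbb EB\ge a\,\mathbb E\tau_0-h^2$. Next take $f_i=1/(\sigma_i+z)$ with $z\ge2$, and write $g=\sum_if_i$. Dropping two negative terms, we get
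$$\frac{r\,\mathbb EB}{z-1}-\frac{a\,\mathbb E\tau_0}z\le\mathbb E\Big[g\Big(\frac r{z-1}-\frac az\Big)-g^2\Big]\le\frac{(mz+a)^2}{4z^2(z-1)^2}.$$
Since $a\le m$, it follows that
$$a\,\mathbb E\tau_0\le h^2z+\frac{(mz+a)^2}{4z(z-1)}\le h^2z+\frac{m^2}4\Big(1+\frac7z\Big).$$
Take $z=m/h$.

(ii) In (8), take $f_i=\sigma_i$ for $i\le j$ and $f_i=0$ otherwise. Pairs with $i\le j<l$ contribute negatively, so
$$r\,\mathbb E_t\sum_{i\le j}\frac{\sigma_i}{1+\sigma_i}\le j(j+1+a).\tag{9}$$
With $j=\lfloor m/2\rfloor$, this gives $r\,\mathbb E_tB\ge j(m-j-1)\ge m^2/4-m/2$.

Now pass to a $G$-orthonormal basis. The matrix $M-\Pi=(M-I)+KK^\top$ has rank at most $n+k$ and lies between $0$ and $S+M$. Hence
$$\operatorname{tr}(\Pi T)\ge r\operatorname{tr}(\Pi(S+M)^{-1})\ge r(B-n).\tag{10}$$
The first identity in (4) finishes the proof.

(iii) Apply (9) with $j=\lfloor m/1000\rfloor$. Markov's inequality gives $B\ge j/2$, except with probability $2(j+1+a)/r\le0.005$. By (4), $\tau(G)\ge\operatorname{tr}(\Pi T)/(200(a+2))$, except with probability $0.005$. Combining these with (10) gives $\tau(G)\ge c_2m^2/s$ for a universal $c_2>0$. ∎

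**Lemma 7 (bounded steps).** *On $\mathcal T_{t+1}$, the form $M_t-M_{t+1}$ is positive semidefinite of rank at most one. There is a universal $C_1$ such that, with probability at least $0.99$, every step $t<q$ is* regular, *meaning that $J_t\preceq C_1J_{t+1}$ and $M_t\preceq C_1M_{t+1}$ on $\mathcal T_{t+1}$.*

*Proof.* Use a $J_t$-orthonormal basis whose first vector is congruent to $v_{t+1}$ modulo $V_t$. Then $\mathcal T_{t+1}=\{y:(Sy)_1=0\}$, and on this hyperplane
$$J_{t+1}(y)=\|y\|^2-y_1^2,\qquad M_{t+1}(y)=y^\top My-\frac{(My)_1^2}{S_{11}+M_{11}}.$$
Also $\|S\|\le\|W\|$ and $S_{11}+M_{11}\le\|W\|+1$. By Cauchy–Schwarz, both comparisons hold with the factor $(\|W\|+1)/S_{11}$.

Put $\rho_0=d/h\ge1$. Except with probability $e^{-d}$, we have $\|W\|\le C_0\rho_0^2$. By a union bound, it suffices to show that $\Pr_t[S_{11}\le c^2\rho_0^2]\le e^{-d}$ whenever $M_{11}\le(C_0+1)\rho_0^2$.

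In (2), condition on all rows of $X$ but the first, and on the direction of the first row. Its length $\rho=\sqrt{S_{11}}$ has density proportional to
$$\rho^{D-k-1}e^{-\beta\rho^2/2}\,\varphi(\rho)^s\,\psi(\rho)^{-r/2},$$
where $\varphi=\det(X^\top E^{-1}X)^{1/2}$ and $\psi=1/((S+M)^{-1})_{11}$. Since $S+M\succeq I$, we have $1\le\psi\le\rho^2+M_{11}$.

By Cauchy–Binet, $\varphi$ is the norm of an affine function of $\rho$. For each $x\in[\rho_0/2,3\rho_0/4]$, linear extrapolation gives
$$\max_{[0,\rho_0]}\varphi\le7\max\{\varphi(x),\varphi(x+\rho_0/4)\}.$$
So $\varphi$ is at least one seventh of this maximum on a subset of $[\rho_0/2,\rho_0]$ of measure at least $\rho_0/4$. Comparing $[0,c\rho_0]$ with this subset gives
$$\Pr[\rho\le c\rho_0]\le2(2c)^{D-k}e^{d/2}\,7^s\,(C\rho_0^2)^{r/2}.$$
Here $D-k\ge d/2$ and $s\le d$. Also $r\log(C\rho_0^2)\le2k(d/k)^{3/4}\log(Cd^2/k^2)\le d$. A small universal $c$ makes the bound at most $e^{-d}$. ∎

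**Proof of (c).** Start with $G=E$ at time $0$ and a counter $n=0$. After reply $t+1$, do the following.

1. Restrict $G$ and $M_t$ to $\mathcal T_{t+1}$. Replace $G^{-1}$ by $G^{-1}+M_{t+1}^{-1}-M_t^{-1}$. By Lemma 7, this is a move with $\theta<1$.
2. If the step was not regular, stop.
3. While $\beta J_{t+1}^{-1}$ has an eigenvalue above $12r$ in a $G$-orthonormal basis, perform a *clip*: make the move with $\theta=1/2$ along a top eigenvector, and increase $n$ by one. Stop if $n$ reaches $\lfloor m/10^4\rfloor$.

This process is adapted and makes a bounded number of moves. Step 1 preserves $G^{-1}-M^{-1}$. So after step 1 and after every clip, $G\preceq M$ and $\operatorname{rank}(M-G)\le n$.

Call a move *counted* unless it is the last move of a run stopped in step 2. The inequality $\beta G\preceq12rJ$ holds initially, since $\beta\le h\le r$, and after every completed step 3. Before a counted move, regularity therefore gives $G\preceq C_1M$ and $\beta G\preceq12C_1rJ$. In a $G$-orthonormal basis,
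$$T\preceq13C_1rI\preceq2c_2kR^4I=\delta\tau_*I,$$
so Lemma 4 applies to every counted move.

Let $n$ and $\tau_{\rm end}$ now denote the final values. Put
$$\Delta=\tau_0-\tau_{\rm end}\in[0,\tau_0],\qquad\Sigma=\sum_{\text{counted moves}}\theta\,\mathcal E\,\mathbf 1_{\tau\ge\tau_*}.$$
We claim that
$$\mathbb E\Sigma\le CR^{-4}(\mathbb E\Delta+1),\qquad a\,\mathbb E\Delta\le4mh+r\,\mathbb En,\qquad5r\,\mathbb En\le a\,\mathbb E\Delta+24r\,\mathbb E\Sigma.\tag{11}$$

The first inequality follows from Lemmas 4 and 5, because $\sum\theta\mathcal D\le\Delta$ by (6). The second follows from Lemma 6(i) and (ii), applied at the stopping time. For the third, consider a clip. By (4), $\|K^\top e\|^2\le\mathcal E$ and Lemma 6(iii),
$$a\,\mathbb E_t\mathcal D\ge\beta\,\mathbb E_t[e^\top\Pi J^{-1}\Pi e]\ge12r\,\mathbb E_t(1-\|K^\top e\|^2)^2\ge12r\big(0.99-2\,\mathbb E_t[\mathcal E\mathbf 1_{\tau\ge\tau_*}]\big).$$
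Multiply by $1/2$ and sum over the clips.

For large $R_0$, the first and third inequalities in (11) give $5r\,\mathbb En\le2a(\mathbb E\Delta+1)$. Substituting into the second yields
$$\mathbb E\Delta\le CR^2h,\qquad\mathbb En\le Ch,\qquad\mathbb E\Sigma\le C\eta k\log R.$$
So the process reaches its clip limit with probability at most $Ch/m\le0.01$. By Lemmas 6(iii) and 7, with probability at least $0.97$ it runs to time $q$ without stopping and has $\tau_{\rm end}\ge\tau_*$. On that event $\Psi(M_q)\le\Psi(G)\le\Sigma$.

Let $V$ be the matrix of queries. Then
$$I-(M_q)_U=U^\top V\big(V^\top(W+I)V\big)^{-1}V^\top U.$$
On the event in (c), the unscaled matrix satisfies $z^\top Wz\le C_0\gamma(d/h)^2\|z\|^2\le\|z\|^2$ on $\mathcal Z$. With (1), this shows that the displayed matrix has at least $k/2$ eigenvalues of size at least $1/4$. Hence $\Psi(M_q)\ge\frac k4\log R$.

By Markov's inequality, the event in (c) has probability at most $0.03+C\eta\le0.1$. Since $q\ge ck\kappa\ell$, Theorem 2 follows. ∎

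## 4. The lower bound in Theorem 1

We recall two observations from [1].

First, a lower bound for $d\times d$ inputs with $d\le N$ transfers by zero padding. Replace the padded output by a rank-$k$ projector on $\mathbb R^d$ that dominates its leading $d\times d$ block. This does not increase the residual.

Second, $Q_p^*\ge k$. If $A=XX^\top$ with $X\in\mathbb R^{N\times k}$ Gaussian, then $\mathrm{OPT}=0$ and the algorithm must find the range of $A$ exactly. After $q<k$ queries spanning $V$, the space $\operatorname{range}(A)\cap V^\perp$ is the range of a fresh Gaussian Schur complement. It is a uniformly random proper nonzero subspace of $V^\perp$, so the algorithm succeeds with probability zero.

**Proposition 8.** *There are universal constants $\kappa_0,C_2$ with the following property. Let $\ell\ge\ell_0$, $\kappa\ge\kappa_0$, $\gamma=\ell^{-2}$ and $C_2k(e^\kappa+\kappa\ell)\le N$. For finite $p$, assume*
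$$e^{p\gamma/4}-1\ge C_2\big(e^\kappa+\kappa\ell/\sqrt p\big)(e^{p\varepsilon}-1).\tag{12}$$
*For $p=\infty$, assume $\gamma\ge4\varepsilon$. Then $Q_p^*\ge ck\kappa\ell$.*

*Proof.* Take $A=I-W$, with $W$ from Theorem 2. With probability at least $0.8$, the event $\mathcal G$ holds and, for finite $p$,
$$\mathrm{OPT}^p=\sum_j(1-\lambda_j)^p\le(1-\gamma)^{p/2}\sum_je^{-p\lambda_j/2}\le Ck(1-\gamma)^{p/2}\big(e^\kappa+\kappa\ell/\sqrt p\big).$$
Work on this event, and suppose that the output $P$ is successful.

Put $B=I-A^2$, so that $W\preceq B\preceq2W$. Let $b_j\ge\gamma$ be the positive eigenvalues of $B$, and let $b_j'$ be the eigenvalues of its compression to $\mathcal N=\ker P$, both in increasing order. By interlacing, $b_j'\le b_j$. The squared singular values of the residual are $1-b_j'$.

If more than $k/2$ of the $b_j'$ were at most $\gamma/2$, then
$$\|A(I-P)\|_{S_p}^p-\mathrm{OPT}^p\ge\tfrac k2\big[(1-\gamma/2)^{p/2}-(1-\gamma)^{p/2}\big]\ge\tfrac k2(1-\gamma)^{p/2}(e^{p\gamma/4}-1).$$
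By (12), this contradicts success. For $p=\infty$, the approximation ratio would be at least $e^{\gamma/4}>1+\varepsilon$, again a contradiction.

Hence $B'=B-\frac\gamma2I$ is positive definite on a subspace $\mathcal N_+\subseteq\mathcal N$ of codimension at most $k/2$ in $\mathcal N$. The matrix $B'$ has exactly $k$ negative eigenvalues. So the $B'$-orthogonal complement of $\mathcal N_+$ contains a $k$-dimensional subspace on which $B'$ is negative definite. Requiring $B'$-orthogonality to all of $\mathcal N$ leaves dimension at least $k/2$. Applying $B'$ gives a subspace of $\operatorname{range}P$, of dimension at least $k/2$, on which $z^\top B'^{-1}z\le0$. On this subspace
$$z^\top W^+z\le(4/\gamma)\|U^\top z\|^2.$$

Let $n=\lceil2\ell\rceil$ and $y=\omega_n(W)z$. Then $U^\top y=U^\top z$, so the map $z\mapsto y$ is injective there. By (F1),
$$y^\top Wy\le n^{-4}z^\top W^+z\le\tfrac\gamma4\|y\|^2.$$
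With $kn$ more queries, all these $y$ lie in the query span. For large $\kappa_0$, this uses at most half the budget of Theorem 2(c). An algorithm using at most the other half therefore succeeds with probability at most $0.2+0.1<2/3$. ∎

**Choice of parameters.** Write $\mathsf A=p^{1/6}\varepsilon^{-1/3}L^{2/3}$ and $\mathsf B=\sqrt{p\min\{p,\Lambda\}}$. If $p\varepsilon\ge1$, then $\mathsf A\le2\mathsf B$. So it suffices to prove $Q_p^*\ge ckx$ for the two values of $x$ below.

Fix a small constant $\eta$. Since $Q_p^*\ge k$, we may assume that $x$ exceeds a large constant depending on $\eta$. In both cases we take $\ell=\eta x/\kappa$ with $\kappa_0\le\kappa\le\Lambda/2$. As $x\le N/k$, the dimension condition of Proposition 8 holds.

*Case 1: $x=\min\{N/k,\Lambda/\sqrt\varepsilon,\mathsf B\}$.* Take $\kappa=\min\{\Lambda/2,\eta x/\ell_0\}$, so that $\ell\ge\ell_0$.

* If $\kappa=\Lambda/2$, then $\gamma\ge\varepsilon/(4\eta^2)$ and $p\gamma\ge\kappa/(2\eta^2)$.
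* Otherwise $\gamma=\ell_0^{-2}$, and $x\le p$ gives $p\gamma\ge\kappa/(\eta\ell_0)$.

For small $\eta$ and $\varepsilon_0$, both cases give $\gamma\ge8\varepsilon$ and make $p\gamma/\kappa$ as large as we wish. This settles $p=\infty$. For finite $p$, (12) holds because $\kappa\ell/\sqrt p\le\kappa$ and
$$\frac{e^{p\gamma/4}-1}{e^{p\varepsilon}-1}\ge e^{p\gamma/8}\ge2C_2e^\kappa.$$

*Case 2: $p\varepsilon\le1$ and $x=\min\{N/k,\mathsf A\}$.* Take $\kappa=\max\{\kappa_0,\frac14\min(L,\Lambda)\}$. Since $\mathsf A\ge(p\varepsilon)^{-1/3}$, we have $\kappa\le C\log x$, so $\ell\ge\ell_0$.

We also have $x\le Cp^{1/6}\varepsilon^{-1/3}\kappa^{2/3}$. This is clear if $\Lambda\ge L/3$. Otherwise $x\le e^{L/3}\le C(p\varepsilon)^{-1/3}$. Since $e^\kappa\le C(p\varepsilon)^{-1/4}$, we conclude that
$$\varepsilon\ell^2\big(e^\kappa+\kappa\ell/\sqrt p\big)\le C\eta^2(p\varepsilon)^{1/3}e^\kappa+C\eta^3\le C\eta^2.$$
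For small $\eta$, this implies (12), because $e^{p\gamma/4}-1\ge p\gamma/4$ and $e^{p\varepsilon}-1\le2p\varepsilon$.

This proves the lower bound. ∎

## 5. The upper bound in Theorem 1

### 5.1 Block deflation

The next lemma shows that a block of $b$ vectors handles $\nu$ outlying eigenvalues in $O(\nu/b)$ extra steps, for half of the starting directions. It needs no eigenvalue separation and no randomness.

**Lemma 9.** *Let $\beta,\eta,\xi\in(0,1]$. Suppose $0\preceq J\preceq(1-2\beta)I$ has at most $\nu$ eigenvalues above $\eta$. Let $\Omega$ be any matrix with $b$ columns, and let*
$$n\ge C\Big(\frac\nu b+\Big(1+\sqrt{\eta/\beta}\Big)\log\frac e{\beta\xi}\Big).$$
*There are a $b\times b$ matrix polynomial $\Phi(y)=\sum_{l\le n}\Phi_ly^l$ with $\Phi(1)=I$ and a subspace $\mathcal C\subseteq\mathbb R^b$ of dimension at least $b/2$ such that*
$$\Big\|\sum_lJ^l\Omega\Phi_lu\Big\|^2\le\xi\|\Omega u\|^2\qquad(u\in\mathcal C).$$

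*Proof.* Let $\mathcal K_j=\operatorname{range}[\Omega,J\Omega,\dots,J^{j-1}\Omega]$ and $\mathcal K_0=0$. The matrix $J$ is block tridiagonal with respect to the spaces $\mathcal K_j\ominus\mathcal K_{j-1}$. Put $B=(1-\beta)I-J\succeq\frac12(I-J)$.

For $u\in\mathbb R^b$, let $\psi=(I-J)^{-1}\Omega u$, with block components $\psi_1,\psi_2,\dots$. Define quadratic forms in $u$ by
$$e_j(u)=\min_{x\in\mathcal K_j}\|\psi-x\|_B^2+\beta\|\psi_{>j}\|^2.$$
They decrease with $j$, and $e_0(u)\le\|\Omega u\|^2/(2\beta)$. The minimizer $x$ for $j=n$ is linear in $u$. So the residual $\Omega u-(I-J)x$ has the required polynomial form, and its squared norm is at most $2e_n(u)$. It suffices to show that $e_n\le\beta\xi e_0$ on a subspace of dimension at least $b/2$.

*One pair of steps.* Fix $j\ge1$ and $u$, and let $\Delta=e_{j-1}-e_{j+1}$. Then $\beta(\|\psi_j\|^2+\|\psi_{j+1}\|^2)\le\Delta$. Obtain $\tilde\psi$ and $z$ from $\psi$ and $\psi_j$ by subtracting their $B$-orthogonal projections onto $\mathcal K_{j-1}$.

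Tridiagonality gives $\tilde\psi=z+\psi_{>j}$. Since $(I-J)\psi\in\mathcal K_1$, it also gives $\psi_{>j}^\top B\tilde\psi=-\beta\|\psi_{>j}\|^2$. With $f=z^\top B\tilde\psi$, we get
$$e_{j-1}=f+\beta\|\psi_j\|^2,\qquad\|z\|_B^2=f+\psi_j^\top J\psi_{j+1}.$$
The $B$-projection of $\tilde\psi$ onto $\mathcal K_j$ has squared $B$-norm at most $\Delta$, and $z\in\mathcal K_j$. Thus $f^2\le\|z\|_B^2\Delta$.

Suppose that $\psi_l^\top J\psi_l\le\eta\|\psi_l\|^2$ for $l=j,j+1$. Then $\psi_j^\top J\psi_{j+1}\le\eta\Delta/(2\beta)$, so $f\le(1+\sqrt{\eta/\beta})\Delta$. Hence
$$e_{j+1}(u)\le(1-\alpha)e_{j-1}(u),\qquad\alpha=\big(2+\sqrt{\eta/\beta}\big)^{-1}.\tag{13}$$

*Counting.* Let $\nu_j$ be the number of eigenvalues above $\eta$ in the $j$-th diagonal block of $J$. Then (13) holds on a subspace of codimension at most $\nu_j+\nu_{j+1}$. The compression of $J$ to the odd blocks is block diagonal, as is its compression to the even blocks. By interlacing, $\sum_j\nu_j\le2\nu$. So at least $n'=\lfloor n/2\rfloor-8\nu/b$ of the pairs $(1,2),(3,4),\dots$ within $\{1,\dots,n\}$ have $\nu_j+\nu_{j+1}\le b/4$.

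Suppose the desired conclusion fails. Then $e_n-\beta\xi e_0$ is positive definite on a subspace of dimension $b'>b/2$. Restrict all the forms to it. By (13), each of the pairs just counted multiplies the determinant by at most $(1-\alpha)^{b'/2}$. The other steps do not increase it. Hence $\beta\xi<(1-\alpha)^{n'/2}$, contradicting the choice of $n$. ∎

### 5.2 The algorithm

The bound $Q_p^*\le N$ follows by reading $A$. For the other bounds, let $H=AA^\top$, draw a standard Gaussian $\Omega\in\mathbb R^{n_1\times b}$ with $b=10k$, and form
$$\mathcal K=\operatorname{range}[\Omega,H\Omega,\dots,H^q\Omega].$$
Let $Y$ consist of the top $k$ Ritz vectors of $H$ in $\mathcal K$. Output a rank-$k$ projector $P$ whose range contains that of $A^\top Y$. This uses $O(kq)$ products.

We work in an eigenbasis of $H$ and write $g_j^\top$ for the rows of $\Omega$. In decreasing order, let $\lambda_j$ be the eigenvalues of $H$, let $\theta_j\le\lambda_j$ be the Ritz values, and let $\rho_j$ be the eigenvalues of the compression of $H$ to $Y^\perp$. Since $Y^\top A(I-P)=0$,
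$$\|A(I-P)\|_{S_p}\le\|(I-YY^\top)A\|_{S_p}=\big\|(\sqrt{\rho_j})_j\big\|_p.\tag{14}$$

If $\operatorname{rank}H\le2k$, then $\mathcal K$ contains the range of $H$ almost surely, and the output is optimal. Assume otherwise. We prove an approximation ratio $e^{C\varepsilon}$ in two settings, each with its own scaling of $A$.

| Setting | Range | Scaling | $\Delta$ | Depth $q$ |
|---|---|---|---|---|
| I | $2\le p\le\infty$ | $\lambda_{2k+1}=1$ | $\varepsilon$ | $C\Lambda/\sqrt\varepsilon$ |
| II | $2\le p\le1/\varepsilon$ | $\mathrm{OPT}^p=k$ | $1/p$ | $C(\mathsf A+\mathsf B)$ |

Here $\mathsf A$ and $\mathsf B$ are as in Section 4. Rescaling $\varepsilon$ by a constant then gives Theorem 1 for $p\ge2$. When $p\varepsilon>1$, we apply Setting II with accuracy $1/p$. The range $p<2$ is treated at the end.

In both settings, $\lambda_j\le1$ for $j>2k$, and $\mathrm{OPT}^p\ge k$ for finite $p$. Let $\Omega_1$ consist of the first $2k$ rows of $\Omega$. By (F3), $\mathbb E\|\Omega_1^+\|^2\le C/k$.

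Write $\omega(x)=\omega_n(1-x)$ with $n=\lceil2/\sqrt\Delta\rceil$. By (F1),
$$(1-x)\,\omega(x)\le\Delta/4\ \text{ on }[0,1],\qquad\omega(x)\ge(x-1)/\Delta\ \text{ on }[1,\infty).\tag{15}$$

Setting II uses one more polynomial, built as in [8]. Let $j=\lceil p/4\rceil$ and let $Z$ be a sum of $j$ independent random signs, so that $x^j=\mathbb E\,T_{|Z|}(x)$. Define
$$\pi(x)=x\,\mathbb E\big[T_{|Z|}(x)\ \big|\ |Z|\le\sqrt{j\Lambda}\,\big].$$
It has degree $O(\mathsf B)$, equals $1$ at $1$, and is at least $1$ on $[1,\infty)$. Hoeffding's inequality gives
$$|\pi(x)|\le1,\qquad\pi(x)^2\le Cx^2\big(x^{p/2}+k/N\big)\qquad(0\le x\le1).\tag{16}$$

### 5.3 The large residual eigenvalues

**Lemma 10.** *With probability at least $0.9$, $\rho_j\le\max\{\lambda_{k+j},1+\Delta\}+C\varepsilon$ for every $j$.*

*Proof.* There is a polynomial $\chi_0$, within the depth budget, such that
$$\chi_0\ge1\text{ on }[1+\Delta,\infty),\qquad|\chi_0|\le\frac\varepsilon\Delta\text{ on }[0,1],\qquad\sum_{j>2k}\chi_0(\lambda_j)^2\le Ck\Big(\frac\varepsilon\Delta\Big)^2.$$
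In Setting I, multiply $x$ by a rescaled filter from (F2) with $\xi=\sqrt{k/N}$. In Setting II, multiply $\pi$ by one with $\xi=p\varepsilon$; that filter has degree $O(\sqrt pL)=O(\mathsf A)$.

Put $\chi=\omega\chi_0$. For each $i$ with $\lambda_i\ge1+\Delta$, take column $i$ of $\chi(H)\Omega\Omega_1^+$ and divide it by $\chi(\lambda_i)$. These columns lie in $\mathcal K$. They form a matrix $Z=U+E$, where $U$ holds the corresponding eigenvectors and $E$ is supported on rows $j>2k$. Let $D$ be the diagonal matrix of these $\lambda_i$. By (15), (F3) and (F4), with probability at least $0.9$,
$$\|(H-I)E\|\le C\varepsilon,\qquad\|E(D-I)\|\le C\varepsilon.$$
In particular, $\|HZ-ZD\|\le C\varepsilon$.

Fix $j$ and put $\mu=\max\{\lambda_{k+j},1+\Delta\}$. Keep only the columns with $\lambda_i\ge\mu+\varepsilon$. At most $k+j-1$ Ritz values exceed $\mu$. By Courant–Fischer, it suffices to show that $x^\top Hx\le\mu+C\varepsilon$ for every unit vector $x$ orthogonal to their Ritz vectors. We have
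$$x^\top Hx\le\mu+\varepsilon+\|x^\top U(D-\mu I)^{1/2}\|^2,\qquad\|E(D-\mu I)^{1/2}\|\le C\sqrt\varepsilon.$$

Let $Y'$ hold the remaining Ritz vectors, with diagonal matrix of Ritz values $\Theta'\preceq\mu I$. Put $X=Y'^\top Z$. Then $x^\top Z=x^\top Y'X$, and
$$(\mu I-\Theta')X+X(D-\mu I)=Y'^\top(ZD-HZ).$$
The integral formula for this Sylvester equation gives
$$\|X(D-\mu I)^{1/2}\|\le C\varepsilon\int_0^\infty\sup_{y\ge\varepsilon}\sqrt y\,e^{-ty}\,dt\le C\varepsilon\int_0^\infty t^{-1/2}e^{-t\varepsilon/2}\,dt\le C\sqrt\varepsilon.$$
Since $U=Z-E$, the claim follows. ∎

### 5.4 The Ritz values

Let $p<\infty$. In Setting I, put $k_0=k$. In Setting II, let $k_0$ be the number of $i\le k$ with $\lambda_i^{p/2}\ge p\varepsilon$.

**Lemma 11.** *With probability at least $0.9$,*
$$\sum_{i\le k_0}\min\{1,\lambda_i\}^{p/2-1}(\lambda_i-\theta_i)\le Ck\varepsilon.$$

*Proof.* Assume $k_0\ge1$. Put $t=\min\{1,\lambda_{k_0}\}^{-p/2}$ and $\gamma=\varepsilon t$. In Setting I, $t=1$. In Setting II, $1\le t\le1/(p\varepsilon)$, so $\gamma\le1/p$. For $i\le k_0$, let
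$$F_i=\{j>2k:\lambda_j\le(1-\gamma)\lambda_i\}.$$

*Step 1: approximate eigenvectors.* We construct $z_i\in\mathcal K$ whose first $2k$ coordinates agree with the $i$-th coordinate vector, such that
$$\mathcal E_i=\sum_{j\in F_i}(\lambda_i-\lambda_j)z_{ij}^2\quad\text{satisfies}\quad\mathbb E\,\mathcal E_i\le C\varepsilon.\tag{17}$$
Write $x_j=\lambda_j/\lambda_i$. For every $\mathbb R^b$-valued polynomial $\phi$ of degree at most $q$, the vector with coordinates $g_j^\top\phi(x_j)$ lies in $\mathcal K$.

In Setting I, take $\phi(x)=x\,\omega(x)\chi(x)u$. Here $\chi$ is the filter (F2) with gap $\gamma$ and $\xi=\sqrt{k/N}$, and $u$ is column $i$ of $\Omega_1^+$. By (15),
$$\mathbb E\,\mathcal E_i\le\varepsilon\,\frac kN\,\mathbb E\|u\|^2\sum_{j\in F_i}\lambda_j\le C\varepsilon.$$

In Setting II, let $\widetilde\Omega$ have rows $\tilde g_j^\top=\pi(x_j)g_j^\top$ for $j\in F_i$. Since $\sum_{j>2k}x_j^{p/2}\le kt$, (16) gives
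$$\lambda_i\,\mathbb E\|\widetilde\Omega\|_F^2\le Ck^2t.$$
We claim that there are a matrix polynomial $\Phi$ of degree $O(\mathsf A)$ with $\Phi(1)=I$ and a subspace $\mathcal C$ of dimension at least $5k$, both depending on $\Omega$ only through $\widetilde\Omega$, such that
$$\sum_{j\in F_i}\big(\tilde g_j^\top\Phi(x_j)u\big)^2\le(p\varepsilon)^2\|\widetilde\Omega u\|^2\qquad(u\in\mathcal C).\tag{18}$$

Put $t_*=L^{2/3}(p\varepsilon)^{-1/3}$. Then $\mathsf A=\sqrt p\,t_*$ and $L/\sqrt{p\gamma}=t_*\sqrt{t_*/t}$. If $t\ge t_*$, the scalar filter (F2) proves (18) with degree $O(L/\sqrt\gamma)=O(\mathsf A)$.

If $t<t_*$, let $v=\lceil\log_2(2t_*/t)\rceil$ and $J=\mathrm{diag}(\omega(x_j)^v)_{j\in F_i}$. At most $2kt$ of these $x_j$ exceed $1-1/p$, and all the others have $\omega(x_j)\le1/4$. By (F1), Lemma 9 applies to $J$ and $\widetilde\Omega$ with
$$\nu=2kt,\qquad\eta=4^{-v},\qquad\beta=cp\gamma,\qquad\xi=(p\varepsilon)^2.$$
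Composing its polynomial with $\omega^v$ proves (18) with degree at most
$$C\sqrt p\;v\,\big(t+L+2^{-v}t_*\sqrt{t_*/t}\big)\le C\sqrt p\,t_*.$$
Here we used $vt\le Ct_*$, $vL\le CL^2\le Ct_*$ and $v2^{-v}\sqrt{t_*/t}\le C$.

Now impose on $\mathcal C$ the $2k-1$ constraints $g_j^\top\Phi(x_j)u=0$ for $j\le2k$, $j\ne i$. The resulting subspace has dimension $b'\ge3k+1$ and is independent of $g_i$. Let $\Pi'$ be its projector, and take
$$u=\Pi'g_i/\|\Pi'g_i\|^2,\qquad\phi=\omega\,\pi\,\Phi u.$$
The first $2k$ coordinates are then as required. Averaging over $g_i$ gives $\mathbb E\,uu^\top=\Pi'/(b'(b'-2))\preceq I/k^2$. By (15) and (18), $\mathbb E\,\mathcal E_i\le C(p\varepsilon)^2t/p\le C\varepsilon$. This proves (17).

*Step 2: comparison with the Ritz values.* Fix $l\le k_0$. Let $\Pi$ project onto the range of $Z=[z_1,\dots,z_l]$, and put $\mu=(1-\gamma)\lambda_l$. By Ky Fan's principle,
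$$\sum_{i\le l}(\lambda_i-\theta_i)\le\sum_{i\le l}\lambda_i-\operatorname{tr}(H\Pi)=\sum_{i\le l}(\lambda_i-\mu)(1-\Pi_{ii})+\sum_{j>2k}(\mu-\lambda_j)\Pi_{jj}.$$
Since $Z^\top Z\succeq I$, we have $\Pi\preceq ZZ^\top$. So the last sum is at most $\mathcal E=\sum_{i\le k_0}\mathcal E_i$.

Let $k_1$ be the number of $i\le k_0$ with $\lambda_{2k+1}\le(1-\gamma)\lambda_i$. We bound the terms of the first sum as follows.

* If $i\le k_1$, then $F_i$ contains every $j>2k$. Also $1-\Pi_{ii}\le\sum_{j>2k}z_{ij}^2$ and $\lambda_i-\mu\le2(\lambda_i-\lambda_{2k+1})$. The term is at most $2\mathcal E_i$.
* If $i>k_1$, then $\mu\ge(1-\gamma)^2\lambda_i$. The term is at most $2\gamma\lambda_i$.

Taking $l=k_1$ gives $\sum_{i\le k_1}(\lambda_i-\theta_i)\le3\mathcal E$. If $k_1<k_0$, taking $l=k_0$ gives
$$\sum_{k_1<i\le k_0}(\lambda_i-\theta_i)\le3\mathcal E+2k\gamma\lambda_{k_1+1}.$$

The weights $w_i=\min\{1,\lambda_i\}^{p/2-1}$ are nonincreasing and at most $1$. If $k_1<k_0$, then $w_{k_1+1}\lambda_{k_1+1}\le2/t$. In Setting I, this holds because $\lambda_{k_1+1}\le2$. In Setting II, it holds because
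$$w_{k_1+1}\lambda_{k_1+1}\le\lambda_{k_1+1}^{p/2}\le(1-\gamma)^{-p/2}\lambda_{2k+1}^{p/2}\le2/t.$$
So the weighted sum is at most $6\mathcal E+4k\varepsilon$. Apply (17) and Markov's inequality. ∎

### 5.5 Conclusion

For $p=\infty$, Lemma 10 with $j=1$ and (14) give the ratio $1+C\varepsilon$.

For $2\le p<\infty$, work on the events of Lemmas 10 and 11, which hold together with probability at least $0.8$. Put $\lambda_*=1+\Delta+C\varepsilon$, with $C$ from Lemma 10. Let $f$ equal $x^{p/2}$ on $[0,\lambda_*]$, and continue it along its tangent line. Then $f$ is convex, and
$$f'(x)\le p\,e^{Cp\varepsilon}\min\{1,x\}^{p/2-1}.$$
By convexity, $\sum_{i\le k}f(\theta_i)+\sum_jf(\rho_j)\le\operatorname{tr}f(H)$. Each index $k_0<i\le k$ has $f(\lambda_i)\le p\varepsilon$. Lemma 11 therefore gives
$$\sum_jf(\rho_j)\le\sum_{j>k}f(\lambda_j)+Ckp\varepsilon\,e^{Cp\varepsilon}.$$

The function $\tilde f(x)=x^{p/2}-f(x)$ is nondecreasing and vanishes on $[0,\lambda_*]$. If $\rho_j>\lambda_*$, Lemma 10 gives $\rho_j\le(1+C\varepsilon)\lambda_{k+j}$. Hence, for every $j$,
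$$\tilde f(\rho_j)\le\tilde f(\lambda_{k+j})+(e^{Cp\varepsilon}-1)\lambda_{k+j}^{p/2}.$$
Adding these bounds and using $k\le\mathrm{OPT}^p$ gives
$$\sum_j\rho_j^{p/2}\le(1+Cp\varepsilon)e^{Cp\varepsilon}\,\mathrm{OPT}^p.$$
By (14), the approximation ratio is at most $e^{C\varepsilon}$.

Finally, let $1\le p<2$, and run the algorithm for $p=2$. Lemma 11 gives
$$\sum_{i\le k}(\lambda_i-\theta_i)\le C\varepsilon\sum_{j>k}\lambda_j.$$
The matrix $\frac12\big(A+(2YY^\top-I)A(2P-I)\big)$ has Schatten-$p$ norm at most that of $A$. It is the sum of $YY^\top A$ and $A(I-P)$, which have orthogonal row spaces and orthogonal column spaces. Therefore
$$\|A(I-P)\|_{S_p}^p-\mathrm{OPT}^p\le\sum_{i\le k}\big(\lambda_i^{p/2}-\theta_i^{p/2}\big)\le\lambda_k^{p/2-1}\sum_{i\le k}(\lambda_i-\theta_i)\le C\varepsilon\,\mathrm{OPT}^p.$$
The rate in Theorem 1 varies by only a constant factor over $1\le p\le2$. This completes the proof of Theorem 1. ∎
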